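\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{pb}{Open Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\de}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Constancy and optimal regularity of stable half-harmonic maps into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal size of the singular set of minimizing half-harmonic maps from domains of $\R^n$ into $\sph^k$, for every $n$ and every $k$. Its codimension is at least $\min\{k,5\}+1$, and this value is attained. For $k\ge3$ the bound holds for all stable stationary maps.

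The main step is a constancy theorem for stable homogeneous maps in dimension $n\le\min\{k,5\}$. For $n=5$ and $5\le k\le12$ the classical average over conformal vector fields of the target cannot give this result. We couple these fields with translations of the domain, using weights that depend on the singular values of the linear part of the map.
\end{abstract}

\section{Introduction}

Given an open set $\Omega\subset\R^n$ and a measurable map $u:\R^n\to\sph^k\subset\R^{k+1}$, consider the energy
\[
E(u,\Omega):=\frac{c_n}{2}\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(y)|^2}{|x-y|^{n+1}}\,dx\,dy,\qquad c_n=\pi^{-\frac{n+1}2}\,\Gamma\big(\tfrac{n+1}2\big).
\]
We always assume that $E(u,\Omega')<\infty$ for $\Omega'\Subset\Omega$, and we write $\tilde u$ for the Poisson extension of $u$ to $\R^{n+1}_+$. The map $u$ is \emph{half-harmonic} in $\Omega$ if it is a weak solution of
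\begin{equation}\label{EL}
(-\Delta)^{\frac12}u=\lambda_u u\quad\text{in }\Omega,\qquad \lambda_u(x):=\frac{c_n}2\int_{\R^n}\frac{|u(x)-u(y)|^2}{|x-y|^{n+1}}\,dy .
\end{equation}
A half-harmonic map is \emph{stationary} if it is also critical for compactly supported deformations of $\Omega$. It is \emph{stable} if
\begin{equation}\label{stab}
\int_\Omega\lambda_u|\varphi|^2dx\le\int_{\R^n}|(-\Delta)^{\frac14}\varphi|^2dx
\end{equation}
for every $\varphi\in H^{\frac12}\cap L^\infty(\R^n,\R^{k+1})$ with compact support in $\Omega$ and $\varphi\cdot u=0$. We call $u$ \emph{minimizing} if no $\sph^k$-valued map that differs from it only on a compact subset of $\Omega$ has smaller energy. Minimizing maps are stable and stationary.

Minimizers with prescribed exterior data exist by the direct method. For $n=1$ they are smooth, by a theorem of Da Lio and Rivi\`ere \cite{DLR}. This fact underlies the work of Hyder and Martinazzi \cite{HM1,HM2} on constancy and multiplicity for the Dirichlet problem on intervals. In higher dimension even the minimizer can be discontinuous, and the first question about the Dirichlet problem is for which $n$ and $k$ this happens. Let $\sing(u)$ be the set of points of $\Omega$ that have no neighbourhood on which $u$ is continuous.

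\begin{thmx}[Millot--Sire \cite{MS}, Moser \cite{Mo}, Millot--Pegon \cite{MP}]\label{thmA}
A minimizing half-harmonic map into $\sph^k$ is smooth outside $\sing(u)$, and $\dim_{\mathcal H}\sing(u)\le n-2$. If $k\ge2$, then $\dim_{\mathcal H}\sing(u)\le n-3$.
\end{thmx}

Here and below, a negative bound means that $\sing(u)$ is empty, and the bound $0$ means that it is locally finite in $\Omega$. For stationary maps one has $\mathcal H^{n-1}(\sing(u))=0$ \cite{MPS}; see \cite{HXZ} for recent work on the structure of singular sets. We know of no bound in the literature that improves on codimension three for any $k$.

For the Dirichlet integral, the corresponding problem was studied by Schoen and Uhlenbeck and by Lin and Wang. It was settled only recently, by Li.

\begin{thmx}[\cite{SU,LW,Li}]\label{thmB}
The singular set of a stable stationary harmonic map from an $n$-manifold into $\sph^k$, $k\ge3$, has dimension at most $n-\min\{k,6\}-1$. This bound is optimal.
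\end{thmx}

\subsection{Regularity and constancy results}

Our main result solves the half-harmonic problem for all $n$ and $k$.

\begin{thm}\label{main}
Let $k\ge1$ and $d:=\min\{k,5\}$. Let $u:\R^n\to\sph^k$ be half-harmonic in $\Omega$, and assume either that $u$ is minimizing, or that $k\ge3$ and $u$ is stable and stationary. Then
\[
\dim_{\mathcal H}\sing(u)\le n-d-1 .
\]
In particular $u$ is smooth if $n\le d$. Conversely, for every $n\ge d+1$ there is a minimizing half-harmonic map $\R^n\to\sph^k$ whose singular set is a subspace of dimension $n-d-1$.
\end{thm}

The upper bound for $k\le2$ is Theorem \ref{thmA}. For $k\ge3$ it rests on the following constancy theorem.

\begin{thm}\label{cone}
Let $k\ge3$ and $2\le n\le\min\{k,5\}$. Let $u:\R^n\to\sph^k$ be $0$-homogeneous, and smooth, half-harmonic and stable in $\R^n\setminus\{0\}$. Then $u$ is constant.
\end{thm}

We also obtain a Liouville theorem that needs no assumption on the growth of the energy.

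\begin{cor}\label{liou}
If $k\ge3$ and $n\le\min\{k,5\}$, every stable stationary half-harmonic map $\R^n\to\sph^k$ is constant.
\end{cor}

\subsection{The borderline dimension five}

The local theory combines two tools: Bochner's formula with a refined Kato inequality, and the stability inequality averaged over the conformal fields $e_i-u^iu$ of the target \cite{Le,SU}. We have no nonlocal substitute for the first. Instead we expand $u$ in spherical harmonics. To control the mean of $u$ we correct the conformal fields by infinitesimal rotations; fields of a similar form appear in low-rank optimization, see \cite{MB}. This proves Theorem \ref{cone} for $n\le4$.

For $n=5$ the average has the wrong sign. At the equator map $(x/|x|,0)$ the summed second variation equals $1.317\ldots-0.1268\ldots\,(k-2)$, which is positive for $k\le12$. The map is unstable in the directions normal to its image, but the five tangential fields outweigh them. Our starting observation is that, for this map, those five fields coincide on $\sph^4$ with the Jacobi fields $\de_iu$. They can therefore be cancelled. (For harmonic maps, conformal fields of the domain were used by Xin \cite{Xin}, and Nakajima \cite{Na} used stability to classify singularities.)

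For a general map we pair directions in the domain and in the target through the singular value decomposition of the linear part of $u$, and we subtract a suitable multiple of $\de_iu$ from the $i$-th conformal field. The cancellation fails only for small singular values. The corresponding target directions are almost normal to the image, and a second stability inequality limits their number. The two inequalities turn out to be incompatible. Their constants matter, so we keep them explicit; all can be checked with a pocket calculator.

Theorem \ref{main} leaves the following questions.

\begin{pb}
For $n=d+1$, is $x/|x|$ the only non-constant minimizing homogeneous map, up to isometries? This is known for $k=1$ \cite{MP}. For harmonic maps, see \cite{BCL,Na}.
\end{pb}

\begin{pb}
For $s\in(0,1)$, is the optimal codimension for minimizing $s$-harmonic maps the smaller of $k+1$ and the first dimension in which the equator map is stable?
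\end{pb}

\section{The second variation at a homogeneous map}

In this section and the next, integrals are taken over $S:=\sph^{n-1}$ with its probability measure, and $\ip{\cdot}{\cdot}$, $\|\cdot\|$ refer to $L^2(S)$. We write $f_\ell$ for the component of degree $\ell$ in the expansion of $f$ in spherical harmonics. If an operator $T$ acts on degree $\ell$ by a scalar, we call this scalar $T_\ell$.

\subsection{Operators on the sphere}

For $0\le\beta\le n-1$ define $\La^{(\beta)}$ by
\[
(-\Delta)^{\frac12}\big(|x|^{-\beta}f(x/|x|)\big)=|x|^{-\beta-1}\big(\La^{(\beta)}f\big)(x/|x|).
\]
The formula for the Fourier transform of homogeneous distributions \cite[Ch.~IV]{SW} gives
\[
\La^{(\beta)}_\ell=\gamma(\ell+\beta)\,\gamma(\ell+n-1-\beta),\qquad \gamma(\tau):=\sqrt2\,\frac{\Gamma(\frac{\tau+1}2)}{\Gamma(\frac\tau2)} .
\]
The function $\gamma$ is increasing, and $\gamma(\tau)\gamma(\tau+1)=\tau$. Set
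\[
\La:=\La^{(0)},\quad \La^*:=\La^{(\frac{n-1}2)},\quad H:=\La^*_0,\quad L:=\La^*-H,\quad J:=\La^*-\La,\quad N:=\La^*-\La^{(1)}.
\]
The number $H$ is the sharp constant in Hardy's inequality for $(-\Delta)^{1/2}$, and $J_0=H$. We use $N$ only for $n=5$.

Put $\mathsf k_t(x,y):=c_n|\sph^{n-1}|(1+t^2-2t\,x\cdot y)^{-\frac{n+1}2}$ and $s_f(x,y):=\frac12|f(x)-f(y)|^2$. Polar coordinates and the substitution $t\mapsto1/t$ show that
\[
\ip f{Lf}=\iint s_fK,\qquad K:=\int_0^\infty t^{\frac{n-1}2}\,\mathsf k_t\,dt,
\]
and that $\La^*-\La^{(\beta)}$ is the integral operator with kernel
\[
\int_0^\infty\Big(\frac{t^\beta+t^{n-1-\beta}}2-t^{\frac{n-1}2}\Big)\mathsf k_t\,dt .
\]
This is a positive mixture of kernels $e^{c\,x\cdot y}$, $c>0$. The eigenvalues of $e^{c\,x\cdot y}$ are proportional to the Bessel functions $I_{\ell+n/2-1}(c)$, so they are positive and decreasing in $\ell$. Hence \emph{$J_\ell$ and $N_\ell$ are positive and decreasing}.

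If $f$ has degree $\ell$, then $x_if=(x_if)_{\ell-1}+(x_if)_{\ell+1}$. Denoting by $\de_if$ the derivative of the $0$-homogeneous extension, restricted to $S$, we have
\begin{equation}\label{shift}
\de_if=(\ell+n-2)(x_if)_{\ell-1}-\ell\,(x_if)_{\ell+1},\qquad \sum_i\|(x_if)_{\ell-1}\|^2=\frac{\ell\,\|f\|^2}{2\ell+n-2}.
\end{equation}
Finally, define $D$ by $\ip f{Df}=\iint s_f\,s_\id K$, where $s_\id=1-x\cdot y$. Expanding the square gives $\sum_i\ip{x_if}{L(x_if)}=\ip f{(L-D+L_1)f}$. With $\nu=\ell+\frac n2-1$ we have $\La^*_\ell\La^*_{\ell\pm1}=(\nu\pm\frac12)^2$, and $\La^*_\ell\ge\nu$ by Lemma \ref{gamma}. So \eqref{shift} yields
\[
D_\ell=L_1+\La^*_\ell-\frac{\nu^2+\frac{2n-3}4}{\La_\ell^*}\ge L_1-\frac{2n-3}{4\nu}\qquad(\ell\ge1).
\]
For $n=4$ one has $L_1=0.962\ldots$ and $D_1=0.465\ldots$. For $n=5$ one has $L_1=0.975\ldots$, $D_1=0.380\ldots$ and $D_2=0.548\ldots$. Therefore
\begin{equation}\label{Dmon}
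D_\ell\ge D_1\quad(\ell\ge1,\ n=4,5),\qquad D_\ell\ge D_2\quad(\ell\ge2,\ n=5).
\end{equation}

\subsection{Stability and Jacobi fields}

Let $u$ be as in Theorem \ref{cone}. On $S$, equation \eqref{EL} reads $\La u=\lambda u$. A smooth map $V:S\to\R^{k+1}$ is called \emph{tangent} if $V\cdot u=0$. Set
\[
Q(V,V'):=\ip V{\La^*V'}-\int\lambda\,V\cdot V',\qquad Q(V):=Q(V,V).
\]

\begin{lem}\label{jac}
Let $V$ be tangent and let $B$ be an antisymmetric matrix. Then
\[
Q(V)\ge0,\qquad Q(Bu,V)=\ip{JBu}V,\qquad Q(\de_iu,V)=\ip{N\de_iu}V .
\]
\end{lem}

\begin{proof}
Insert $\varphi=|x|^{-\frac{n-1}2}\zeta(\log|x|)V(x/|x|)$, with $\zeta\in C_c^\infty(\R)$, in \eqref{stab}. By the ground state representation \cite[Prop.~4.1]{FLS}, the right-hand side minus the left-hand side is $|\sph^{n-1}|\,Q(V)\int\zeta^2+O(\int\zeta'^2)$. Dilating $\zeta$ gives $Q(V)\ge0$. The second claim follows from $\La Bu=\lambda Bu$. Differentiating \eqref{EL} shows that $\La^{(1)}\de_iu-\lambda\de_iu$ is parallel to $u$, which gives the third.
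\end{proof}

We use the notation
\begin{gather*}
a_\ell:=\|u_\ell\|^2,\qquad \bar u:=u_0,\qquad \delta:=1-a_0,\qquad \kappa:=H-J_1,\qquad R:=\iint s_u^2K,\\
X:=\sum_{\ell\ge2}(\La_\ell-\La_1)a_\ell,\qquad w:=\sum_{\ell\ge2}(J_1-J_\ell)u_\ell .
\end{gather*}
Then $\sum a_\ell=1$, and $u$ is constant if and only if $\delta=0$. Moreover
\begin{gather}
\bar\lambda:=\int\lambda=\La_1\delta+X,\qquad Ju=J_1u+\kappa\bar u-w,\label{basic}\\
\ip u{Ju}=J_1+\kappa a_0-\sum_{\ell\ge2}(J_1-J_\ell)a_\ell.\label{uJu}
\end{gather}
Since $\iint s_\id^2K=D_1$, the Cauchy--Schwarz inequality and \eqref{Dmon} give
\begin{equation}\label{Rlow}
R\ge\ip u{Du}^2/D_1\ge D_1\delta^2\qquad(n=4,5).
\end{equation}

\subsection{Variations of the target}

Fix an orthonormal basis $(e_i)$ of $\R^{k+1}$ and a vector $p$. Write $v^i=v\cdot e_i$, and set
\[
B_iv:=(p\cdot v)e_i-v^ip,\qquad P_i:=e_i-u^iu,\qquad W_i:=P_i-B_iu .
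\]
The matrices $B_i$ are antisymmetric, and the fields $W_i$ are tangent.

\begin{lem}\label{sub}
Let $\mathcal I$ be a set of $j$ indices. Put $\psi:=\sum_{\mathcal I}u^ie_i$ and $\omega:=(p\cdot u)\psi-|\psi|^2p$. Then
\begin{align*}
\sum_{\mathcal I}Q(W_i)={}&j(H-\bar\lambda)+\ip\psi{(3\La+J-3H)\psi}-\iint s_\psi s_uK+\ip{|\psi|^2u-2\omega}{Ju}\\
&-2H\,p\cdot(j\bar u-\psi_0)+\sum_{\mathcal I}\ip{B_iu}{JB_iu}.
\end{align*}
\end{lem}

\begin{proof}
We have $s_{u^iu}=s_{u^i}+u^i(x)u^i(y)s_u$ and $\psi(x)\cdot\psi(y)=\frac12(|\psi(x)|^2+|\psi(y)|^2)-s_\psi$. Also $\int s_uK\,dy=u\cdot Lu$. Hence
\[
\sum_{\mathcal I}\ip{P_i}{LP_i}=\ip\psi{L\psi}+\int|\psi|^2\,u\cdot Lu-\iint s_\psi s_uK .
\]
Now use $\sum_{\mathcal I}|P_i|^2=j-|\psi|^2$, $L=\La+J-H$, $u\cdot\La u=\lambda$ and $\int\lambda|\psi|^2=\ip\psi{\La\psi}$. This gives the formula for $p=0$.

By Lemma \ref{jac}, $Q(B_iu)=\ip{B_iu}{JB_iu}$. By the same lemma and the antisymmetry of $B_i$,
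\[
Q(B_iu,P_i)=\ip{JB_iu}{e_i-u^iu}=H\,e_i\cdot B_i\bar u+\ip{u^iB_iu}{Ju}.
\]
It remains to note that $\sum_{\mathcal I}u^iB_iu=\omega$.
\end{proof}

\begin{lem}\label{full}
If $p=\rho\bar u$ with $\rho\ge1$, then
\begin{align*}
\sum_{i=1}^{k+1}Q(W_i)\le{}&(k-2)(H-\La_1\delta-X)-2(k-1)\rho Ha_0+(J_1+\kappa a_0)\big(2+(k\rho^2-2\rho)a_0\big)\\
&-R-2\sum_{\ell\ge2}(J_1-J_\ell)a_\ell+\frac\rho{2\kappa}\|w\|^2 .
\end{align*}
\end{lem}

\begin{proof}
Take all indices in Lemma \ref{sub}. Since
\[
\sum_i\ip{B_iu}{JB_iu}=(k-1)\ip{p\cdot u}{J(p\cdot u)}+|p|^2\ip u{Ju}\le k|p|^2\ip u{Ju},
\]
the sum is at most
\[
(k-2)(H-\bar\lambda)+(2+k\rho^2a_0)\ip u{Ju}-R-2(k-1)\rho Ha_0-2\int(p\cdot u)\,u\cdot Ju .
\]
Write $p\cdot u=\rho(a_0+\chi)$, where $\int\chi=0$. By \eqref{basic},
\[
\int\chi\,u\cdot Ju=\kappa\|\chi\|^2-\ip{\chi u}w\ge-\frac{\|w\|^2}{4\kappa}.
\]
We conclude with \eqref{basic} and \eqref{uJu}, since $k\rho^2\ge2\rho$.
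\end{proof}

\section{Proof of Theorem \ref{cone}}

Assume by contradiction that $\delta>0$.

\subsection{Dimensions two, three and four}

The relevant constants are
\[
\begin{array}{c|cccc}
n&2&3&4&5\\\hline
H&0.2285&0.6366&1.0942&1.5708\\
\La_1&1&1.2732&1.5&1.6977\\
J_1&0.0942&0.2976&0.5563&0.8488
\end{array}
\]
In each case $J_1\le2\kappa$. Since $\|w\|^2\le J_1\sum_{\ell\ge2}(J_1-J_\ell)a_\ell$, the last two terms in Lemma \ref{full} have non-positive sum. With $\rho=1$ we obtain
\begin{equation}\label{low}
R\le\delta(1-\delta)\big[kJ_1-(k-2)\La_1\big]+\delta^2\big[(k-2)(H-\La_1)+2J_1\big].
\end{equation}
Both brackets are decreasing in $k$. For $n=2,3$ and $k=3$ both are negative, which is absurd. For $n=k=4$ the first is negative and the second is less than $0.31<D_1$, contradicting \eqref{Rlow}. This proves the theorem for $n\le4$.

For $n=k=5$ the brackets equal $-0.8488\ldots$ and $1.3170\ldots$. Thus \eqref{low} and \eqref{Rlow} only give $a_0<0.53$, for every $k\ge5$.

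\subsection{Dimension five: two inequalities from the target}

From now on $n=5$ and $k\ge5$. Decimals in inequalities are rounded in the safe direction. Put $\mu=\ell(\ell+3)$ and $\theta_\ell:=(\La^*_\ell)^2-\mu-2$. The relation $\gamma(\tau)\gamma(\tau+1)=\tau$ gives
\begin{equation}\label{five}
\La_\ell=\frac{\mu\,\La_\ell^*}{\mu+2},\qquad J_\ell=\frac{2\La^*_\ell}{\mu+2},\qquad N_\ell=\frac{\theta_\ell}{\La^*_\ell}.
\end{equation}
By Lemma \ref{gamma},
\begin{equation}\label{theta}
0.48\le\theta_\ell\le0.5,\qquad \ell+1.5\le\La_\ell^*\le\ell+1.54\qquad(\ell\ge2).
\end{equation}
The first values are
\[
\begin{array}{c|cccc}
\ell&0&1&2&3\\\hline
\La^*_\ell&\pi/2&8/\pi&9\pi/8&128/(9\pi)\\
\La_\ell&0&1.697653&2.945243&4.074367\\
J_\ell&1.570796&0.848826&0.589049&0.452707\\
N_\ell&0.297557&0.190285&0.138986&0.109209\\
D_\ell&0&0.380569&0.548785&0.643106
\end{array}
\]
and $\kappa=0.721970$. We measure the distance of $u$ from the equator map by
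\begin{gather*}
A:=\sum_{\ell\ge2}a_\ell,\qquad \alpha:=a_0+A=1-a_1,\qquad Y:=\sum_{\ell\ge2}(\La_\ell-\La_2)a_\ell,\\
R_0:=\iint(s_u-s_\id)^2K,\qquad \xi:=X+0.17a_0 .
\end{gather*}
Thus $X=(\La_2-\La_1)A+Y$. With $\mathcal J:=\sum_{\ell\ge2}(J_2-J_\ell)a_\ell$, the monotonicity of $J_\ell$ gives
\begin{equation}\label{wb}
\|w\|^2\le(J_1-J_2)^2A+(2J_1-J_2)\mathcal J\le0.0675A+1.11\mathcal J .
\end{equation}
By \eqref{Dmon},
\begin{equation}\label{RR}
R=R_0+2\ip u{Du}-D_1\ge R_0+D_1(1-2a_0)+0.336A .
\end{equation}
Using the singular value decomposition, we choose the coordinates of $\R^5$ and the basis $(e_i)$ so that
\[
u_1=\sum_{i=1}^5\sqrt{q_i}\,x_ie_i,\qquad q_i\ge0,\qquad \sum_{i=1}^5q_i=5a_1 .
\]

\begin{lem}\label{L1}
We have $a_0\le0.34$, $\alpha\le0.355$ and $\xi\le0.313$. For $p=\frac43\bar u$,
\begin{equation}\label{M0}
\sum_{i=1}^{k+1}Q(W_i)\le0.9366-2.64a_0-4.535A-3Y-R_0 .
\end{equation}
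\end{lem}

\begin{proof}
Take $\rho=\frac43$ in Lemma \ref{full}. The coefficient of $k$ is at most $-0.12-0.98a_0+1.29a_0^2$, which is negative because $a_0<0.53$. So we may replace $k$ by $5$ in the bound. Using \eqref{wb} we get
\[
0\le\sum_iQ(W_i)\le1.3171-4.936a_0+4.493a_0^2-4.199A-3Y-R .
\]
By \eqref{Rlow} this implies $0\le0.9366-4.174a_0+4.113a_0^2$. The polynomial is negative on $[0.34,0.53]$, so $a_0\le0.34$. Inserting \eqref{RR} instead of \eqref{Rlow}, and using $a_0^2\le0.34a_0$, gives \eqref{M0}. The bounds on $\alpha$ and $\xi$ follow because the right-hand side of \eqref{M0} is non-negative.
\end{proof}

The next lemma limits the number of small singular values. Set
\[
\ve:=0.1268+\xi,\qquad \bar q:=\min\Big\{0.6,\frac\ve{0.386}\Big\},\qquad Z:=\sum_{i=1}^5\Big(1-\frac{q_i}{\bar q}\Big)_+ .
\]

\begin{lem}\label{L2}
We have $\ \ve\,(1+Z)\le4.21\xi-1.21Y+0.48a_0+\frac12R_0$.
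\end{lem}

\begin{proof}
We apply Lemma \ref{sub} with $p=\bar u$ and $\mathcal I=\{6\}\cup\{i\le5:q_i<\bar q\}$. The index $6$ is available because $k\ge5$. We estimate the terms in turn.

The operator norm of $B_i$ is $(a_0-(\bar u^i)^2)^{1/2}$, and $\ip u{Ju}\le H-\kappa\delta\le H-0.46$. So the last two terms in Lemma \ref{sub} add up to at most
\[
-(ja_0-\|\psi_0\|^2)(H+0.46).
\]

Let $v:=(J-J_1)u=\kappa\bar u-w$. Pointwise we have $\omega\cdot u=0$, $|\omega|\le\sqrt{a_0}\,|\psi|$ and $\big||\psi|^2u-\frac12\psi\big|=\frac12|\psi|$. Therefore
\begin{align*}
\ip{|\psi|^2u-2\omega}{Ju}&\le\tfrac12\ip\psi{(J+J_1)\psi}+\big(\tfrac12+2\sqrt{a_0}\big)\|\psi\|\,\|v\|\\
&\le\tfrac12\ip\psi{(J+J_1)\psi}+\big(\tfrac18+\tfrac43a_0\big)\|\psi\|^2+\tfrac54\big(\kappa^2a_0+\|w\|^2\big).
\end{align*}

Since $0\le s_\psi\le s_u$,
\[
s_\psi(0.73s_\id-s_u)\le s_u\big(0.73(s_\id-s_u)-0.27s_u\big)_+\le\tfrac12(s_u-s_\id)^2 .
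\]
Hence $\iint s_\psi s_uK\ge0.73\ip\psi{D\psi}-\frac12R_0$.

Put $\nu_\ell:=3\La_\ell+\frac32J_\ell+\frac12J_1-3H+\frac18-0.73D_\ell$. Collecting terms and using stability,
\begin{align*}
j\,(0.1268+X+0.333a_0)\le{}&(H+0.46)\|\psi_0\|^2+\sum_\ell\nu_\ell\|\psi_\ell\|^2+\tfrac43a_0\|\psi\|^2\\
&+0.652a_0+\tfrac54\|w\|^2+\tfrac12R_0 .
\end{align*}
Here $\nu_0+H+0.46\le0.225$ and $\nu_1\le1.926$. For $\ell\ge2$, \eqref{Dmon} gives
\[
\nu_\ell\le5.156+3(\La_\ell-\La_2)-\tfrac32(J_2-J_\ell),
\]
and the right-hand side is positive. Moreover
\[
\|\psi_\ell\|^2\le a_\ell,\qquad \|\psi_1\|^2=\tfrac15\sum_{q_i<\bar q}q_i,\qquad \tfrac43\|\psi\|^2\le0.474+0.16(j-1).
\]
Together with \eqref{wb} this yields
\[
\ve+\sum_{q_i<\bar q}(\ve-0.386q_i)\le5.241A+3Y+1.191a_0+\tfrac12R_0 .
\]
The left-hand side is at least $\ve(1+Z)$. The lemma follows because $4.21(\La_2-\La_1)>5.241$ and $4.21\cdot0.17+0.48>1.191$.
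\end{proof}

\subsection{Dimension five: translations of the domain}

For $0\le q\le5$ define
\[
G(q):=\frac{16N_0+9N_2}{25}\,q-\frac{N_2}5,\qquad b(q):=\frac45\sqrt q\,\Big(N_0-\frac{N_0-N_2}5\,q\Big).
\]

\begin{lem}\label{L3}
Let $p=\frac43\bar u$. Let $t_1,\dots,t_5\in[0,1]$ satisfy $t_i^2q_i\le1$ and $1-t_i^2\le q_i/3$. Then
\begin{align*}
\sum_{i=1}^5\big(Q(W_i-t_i\de_iu)-Q(W_i)\big)\le{}&\sum_{i=1}^5\big(t_i^2G(q_i)-2t_ib(q_i)\big)\\
&+0.022+1.732a_0+2.797A+1.976Y .
\end{align*}
\end{lem}

\begin{proof}
The left-hand side equals
\[
\sum t_i^2Q(\de_iu)-2\sum t_iQ(P_i,\de_iu)+2\sum t_iQ(B_iu,\de_iu).
\]
We treat the three sums separately, and we write $r:=u-u_1$. For any operator $T$ that is scalar on each degree, the form $\sum_i\ip{\de_if}{T\de_if}$ is rotation invariant, hence diagonal. By \eqref{shift} it equals
\begin{equation}\label{diag}
\sum_{\ell\ge1}\frac{\mu}{2\ell+3}\big((\ell+3)T_{\ell-1}+\ell\,T_{\ell+1}\big)\|f_\ell\|^2 .
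\end{equation}

\smallskip\noindent\emph{The first sum.} For $T=N$, the relations \eqref{five} and $\La^*_\ell\La^*_{\ell+1}=(\ell+2)^2$ show that the coefficient in \eqref{diag} is
\[
\La_\ell\Big(1-\theta_\ell\,\frac{\mu+1}{\mu+2+\theta_\ell}\Big).
\]
This is at most $0.568\La_\ell$ for $\ell\ge2$: use the table for $\ell=2$ and \eqref{theta} for $\ell\ge3$. The term $\ell=1$ contributes $\frac15(16N_0+4N_2)a_1=\sum G(q_i)+N_2\alpha$. So
\begin{equation}\label{Gsum}
\sum_iQ(\de_iu)\le\sum_iG(q_i)+N_2\alpha+0.568(\La_2A+Y).
\end{equation}

We also need a lower bound for each term. By \eqref{shift}, $\de_iu_1=4(x_iu_1)_0-(x_iu_1)_2$, where
\[
(x_iu_1)_0=\tfrac15\sqrt{q_i}\,e_i,\qquad \|x_iu_1\|^2=\tfrac1{35}(5a_1+2q_i).
\]
The functions $\de_ir$ and $x_ir$ have mean zero, and $(\de_ir)_2=6(x_ir)_2$. The constraint $|u|=1$ gives $\|x_iu_1+x_ir\|^2=\frac15$. Hence
\[
2\ip{\de_iu_1}{N\de_ir}=-12N_2\ip{x_iu_1}{x_ir}\ge6N_2\big(\|x_iu_1\|^2-\tfrac15\big).
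\]
Dropping $\ip{\de_ir}{N\de_ir}\ge0$, we find $Q(\de_iu)\ge G(q_i)-N_2\alpha$. Multiply this by $1-t_i^2$, sum, and subtract from \eqref{Gsum}. Since $\sum(1-t_i^2)\le\frac53$, we get
\begin{equation}\label{S1}
\sum t_i^2Q(\de_iu)\le\sum t_i^2G(q_i)+0.371\alpha+1.673A+0.568Y .
\end{equation}

\smallskip\noindent\emph{The second sum.} Since $u\cdot\de_iu=0$, we may replace $N$ by $N':=N-N_2$ in $\ip{u^iu}{N\de_iu}$. The operator $N'$ annihilates degree two, and $\|u^i\|^2=\frac15q_i+\|r^i\|^2$. Therefore
\[
Q(P_i,\de_iu)=\ip{e_i-u^iu}{N\de_iu}=b(q_i)-\tfrac45(N_0-N_2)\sqrt{q_i}\,\|r^i\|^2-\ip{u^iu}{N'\de_ir}.
\]
As $t_i\sqrt{q_i}\le1$, the middle term contributes at most $0.254\alpha$ to $-2\sum t_iQ(P_i,\de_iu)$. In the last term we split $\de_ir=\de_iu_2+\de_iu_{\ge3}$.

The function $N'\de_iu_2$ is odd. Let $u_{\rm e}$ and $u_{\rm o}$ be the even and odd parts of $u$. From $|u|=1$ we get $u_{\rm e}\cdot u_{\rm o}=0$. So the odd part of $u\otimes u$ has squared norm $2\int|u_{\rm e}|^2|u_{\rm o}|^2\le2\alpha$. By \eqref{diag},
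\[
\sum_i\|N'\de_iu_2\|^2=\Big(\tfrac{50}7(N_1-N_2)^2+\tfrac{20}7(N_3-N_2)^2\Big)a_2\le0.0214A .
\]
It follows that
\[
2\sum_i|\ip{u^iu}{N'\de_iu_2}|\le0.414\sqrt{A\alpha}\le0.414A+0.207a_0 .
\]

For the higher modes we use the Cauchy--Schwarz inequality with weight $L$. On one side, $L_\ell-L_1\le\La_\ell-\La_1$ for $\ell\ge1$ and \eqref{RR} give
\[
\sum_i\ip{u^iu}{L(u^iu)}\le\iint(2s_u-s_u^2)K\le2L_1-D_1+2X\le1.571+2X .
\]
On the other side, \eqref{five} and \eqref{theta} give $\frac3{m+1}N_2\le N_m\le N_2$ and $L_m\ge m-1$ for $m\ge2$. Hence
\[
\frac{(N'_m)^2}{L_m}\le N_2^2\,\frac{m-2}{(m+1)(m+2)} .
\]
For $T=(N')^2/L$ and $\ell\ge3$, the coefficient in \eqref{diag} is then at most $N_2^2$ times
\[
\ell-2+\frac1{2\ell+3}\Big(1-\frac{16}{\ell+1}-\frac{12}{\ell+2}\Big)\le\ell-1.9\le\La_\ell-\La_2 .
\]
In the last step we used $\La_\ell\ge\ell+1.5-J_3$. Thus
\[
2\sum_i|\ip{u^iu}{N'\de_iu_{\ge3}}|\le2N_2\sqrt{(1.571+2X)Y}\le0.022+0.028X+1.38Y .
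\]
Altogether,
\begin{equation}\label{S2}
-2\sum t_iQ(P_i,\de_iu)\le-2\sum t_ib(q_i)+0.022+0.461a_0+0.703A+1.408Y .
\end{equation}

\smallskip\noindent\emph{The third sum.} Both $B_iu$ and $\de_iu$ are Jacobi fields. By Lemma \ref{jac}, $Q(B_iu,\de_iu)$ therefore equals both $\ip{B_iu}{N\de_iu}$ and $\ip{B_iu}{J\de_iu}$. So it also equals $\ip{B_iu}{M\de_iu}$, where $M:=\frac13(4N-J)$. By \eqref{shift} and the antisymmetry of $B_i$,
\[
Q(B_iu,\de_iu)=\sum_{\ell\ge0}\eta_\ell\,\ip{x_iB_iu_\ell}{u_{\ell+1}},\qquad \eta_\ell:=(\ell+4)M_\ell+\ell M_{\ell+1}.
\]
The term $\ell=0$ is non-positive, because $M_0<0$ and $e_i\cdot B_i\bar u\ge0$. The table gives $|\eta_1|\le0.158$. For $\ell\ge2$ we have $3\La^*_\ell M_\ell=4\theta_\ell-2-2\theta_\ell/(\mu+2)$. So $|M_\ell|\le0.055/(\ell+1.5)$ by \eqref{theta}, and again $|\eta_\ell|\le0.158$. The matrix $\sum_it_ix_iB_i$ has norm at most $|p|=\frac43\sqrt{a_0}$, and $\sum_{\ell\ge1}\sqrt{a_\ell a_{\ell+1}}\le\sqrt A$. Hence
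\begin{equation}\label{S3}
2\sum t_iQ(B_iu,\de_iu)\le0.422\sqrt{a_0A}\le0.9a_0+0.05A .
\end{equation}
Adding \eqref{S1}, \eqref{S2} and \eqref{S3} proves the lemma.
\end{proof}

We now choose the weights. Set $t(q):=1$ for $q\le1$ and $t(q):=b(q)/G(q)$ for $1\le q\le5$. Put
\[
h(q):=t(q)^2G(q)-2t(q)b(q)+0.26-0.054q .
\]

\begin{lem}\label{L4}
The numbers $t_i=t(q_i)$ satisfy the hypotheses of Lemma \ref{L3}, and
\[
\sum_{i=1}^5h(q_i)\le0.2323\,Z+1.16\,(0.105-\xi)_+ .
\]
\end{lem}

\begin{proof}
To six decimals,
\[
G=0.240471q-0.027797,\qquad b=\sqrt q\,(0.238046-0.025371q).
\]
The function $G-\sqrt q\,b$ is increasing and vanishes at $q=1$. So $0\le t\sqrt q\le1$ on $[1,5]$. Next,
\begin{align*}
b^2-(1-\tfrac q3)G^2&=q\,(0.019919q^2-0.074362q+0.070292)-0.000773,\\
b^2-(0.26-0.054q)G&=0.000644q^3+0.000906q^2-0.007358q+0.007227 .
\end{align*}
The quadratic factor in the first line exceeds $0.00085$ everywhere, so the first line is positive for $q\ge1$. The minimum of the second line over $q\ge0$ is attained near $q=1.54$ and exceeds $0.0003$. Hence $1-t^2\le q/3$ and $h\le0$ on $[1,5]$.

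On $[0,1]$ the function
\[
h=0.232203+0.186471q-0.476091\sqrt q+0.050743q^{3/2}
\]
is convex, with $h(0)\le0.2323$, $h(0.328)\le0.0303$, $h(0.6)<0$ and $h(1)<0$. It follows that $h\le0$ on $[0.6,5]$, and that
\[
h(q)\le0.2323\,(1-q/\bar q)_++h(\bar q)_+\qquad\text{on }[0,0.6].
\]
Since $\bar q\ge0.328$, convexity also gives
\[
h(\bar q)_+\le0.1114\,(0.6-\bar q)\le0.29\,(0.105-\xi)_+ .
\]
Finally, at most four of the $q_i$ lie below $0.6$, because their mean is $a_1\ge0.645$.
\end{proof}

\medskip
\noindent\emph{Proof of Theorem \ref{cone} (completed).}
Take $p=\frac43\bar u$. Apply stability to the fields $W_i-t(q_i)\de_iu$ for $i\le5$ and to $W_i$ for $i\ge6$, and add. We have $\sum_{i\le5}(0.054q_i-0.26)=-1.03-0.27\alpha$. So Lemmas \ref{L1} and \ref{L3} give
\begin{align*}
0&\le-0.0714-1.178a_0-2.008A-1.024Y-R_0+\sum h(q_i)\\
&\le-0.0714-1.6\xi+0.58Y-0.9a_0-R_0+\sum h(q_i).
\end{align*}
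Since $0.1268\le\ve\le0.44$, Lemma \ref{L2} gives
\[
0.2323\,Z\le-0.2323+\frac{0.978\,\xi}{0.1268+\xi}-0.63Y+0.88a_0+0.92R_0 .
\]
Combining these two inequalities with Lemma \ref{L4}, we arrive at
\begin{equation}\label{final}
0.3037\le\frac{0.978\,\xi}{0.1268+\xi}-1.6\xi+1.16\,(0.105-\xi)_+ .
\end{equation}
For $c>0$ and $\xi\ge0$, the inequality of arithmetic and geometric means yields
\[
\frac{0.978\,\xi}{0.1268+\xi}-c\,\xi\le\big(\sqrt{0.978}-\sqrt{0.1268\,c}\big)^2 .
\]
This is less than $0.291$ for $c=1.6$ and less than $0.158$ for $c=2.76$. So the right-hand side of \eqref{final} is less than $\max\{0.291,\ 0.158+0.122\}=0.291$. This contradiction proves the theorem. \hfill$\square$

\section{Proof of Theorem \ref{main} and Corollary \ref{liou}}

\subsection{The upper bound}

Set $\Theta(x,r):=r^{1-n}\int_{B_r^+(x)}|\nabla\tilde u|^2$. We recall two facts from \cite{MPS} about stationary half-harmonic maps into spheres.
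\begin{itemize}
\item[(i)] Stationarity is equivalent to the vanishing of the inner variation of $\int|\nabla\tilde u|^2$ along vector fields that are compactly supported in $\R^{n+1}_+\cup\Omega$ and tangent to $\Omega$. Consequently $\Theta(x,\cdot)$ is non-decreasing, and it is constant only if $\tilde u$ is $0$-homogeneous about $x$.
\item[(ii)] There are $\ve_0,\vartheta>0$ such that, if $B_{2r}(x)\subset\Omega$ and $\Theta(x,r)\le\ve_0$, then $u$ is smooth in $B_{\vartheta r}(x)$ and $|\nabla u|\le(\vartheta r)^{-1}$ there.
\end{itemize}
The next lemma adapts the capacity argument of Hong and Wang \cite{HW}.

\begin{lem}\label{comp}
Let $k\ge3$. Let $u^{(m)}:\R^n\to\sph^k$ be stable and stationary in open sets that exhaust $\R^n$. Then a subsequence of the extensions converges strongly in $H^1_{\rm loc}(\overline{\R^{n+1}_+})$ to the extension of a map $u$ that is stable and stationary in $\R^n$.
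\end{lem}

\begin{proof}
Let $v$ be stable in $\Omega$, and let $\eta\in C^\infty_c(\R^{n+1}_+\cup\Omega)$. Sum \eqref{stab} over $\varphi=\eta(e_i-v^iv)$. Using $2\eta(x)\eta(y)\le\eta(x)^2+\eta(y)^2$ and $1-(v(x)\cdot v(y))^2\le|v(x)-v(y)|^2$, we get
\[
(k-2)\int_\Omega\lambda_v\eta^2\le k\int_{\R^n}|(-\Delta)^{\frac14}\eta|^2\le k\int_{\R^{n+1}_+}|\nabla\eta|^2 .
\]
Testing $\Delta\tilde v=0$ with $\eta^2\tilde v$ then gives
\begin{equation}\label{cacc}
\int_{\R^{n+1}_+}\eta^2|\nabla\tilde v|^2\le2\int_\Omega\lambda_v\eta^2+4\int_{\R^{n+1}_+}|\nabla\eta|^2\le10\int_{\R^{n+1}_+}|\nabla\eta|^2 .
\end{equation}

Along a subsequence, therefore, $u^{(m)}\to u$ a.e., the extensions converge weakly in $H^1_{\rm loc}$, and their energy densities converge to a measure $\mathfrak m$. The set
\[
\Sigma:=\big\{x\in\R^n:\mathfrak m\big(\overline{B_r^+(x)}\big)\ge\ve_0r^{n-1}\text{ for all }r>0\big\}
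\]
is closed and has locally finite $\mathcal H^{n-1}$-measure. Hence it has zero $H^1$-capacity in $\R^{n+1}$. Since \eqref{cacc} passes to $\mathfrak m$, we get $\mathfrak m(\Sigma)=0$. Away from $\Sigma$ the convergence is strong by (ii), so it is strong everywhere.

The equation and stationarity pass to the limit. To obtain \eqref{stab} for $u$ and $\varphi$, apply it to $u^{(m)}$ and $\varphi-(\varphi\cdot u^{(m)})u^{(m)}$. These fields converge to $\varphi$ in $H^{1/2}$, and Fatou's lemma applies on the left-hand side.
\end{proof}

\medskip
\noindent\emph{Proof of the upper bound in Theorem \ref{main}.}
By Theorem \ref{thmA} we may assume $k\ge3$. Properties (i), (ii) and Lemma \ref{comp} are what Federer's dimension reduction requires; see \cite[Appendix A]{Si} and \cite[Section 7]{MPS}. If the bound fails, the reduction produces a non-constant, stable, stationary, $0$-homogeneous map on $\R^n$ of the form $v(x')$, with $x'\in\R^j$ and $j\le d$, which is smooth for $x'\neq0$.

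A jump has locally infinite energy, so $j\ge2$. The map $v$ is half-harmonic in $\R^j\setminus\{0\}$. It is also stable there, as one sees by testing \eqref{stab} with $\varphi(x')\zeta(x''/\varrho)$ and letting $\varrho\to\infty$. This contradicts Theorem \ref{cone}. \hfill$\square$

\medskip
\noindent\emph{Proof of Corollary \ref{liou}.}
By Lemma \ref{comp} and (i), a sequence $u(\varrho_m\,\cdot)$ with $\varrho_m\to\infty$ converges strongly to a $0$-homogeneous stable stationary map. The limit is smooth by the upper bound in Theorem \ref{main}, hence constant. Thus $\Theta(0,\varrho_m)\to0$, and monotonicity forces $\nabla\tilde u\equiv0$. \hfill$\square$

\subsection{Optimality}

The following examples complete the proof of Theorem \ref{main}. They are the counterparts of those of Lin \cite{Lin} and J\"ager and Kaul \cite{JK}, and we follow the ideas of these papers.

\begin{prop}
Let $n\ge d+1$, and write $x=(x',x'')\in\R^{d+1}\times\R^{n-d-1}$. Then $u_*(x):=x'/|x'|\in\sph^d\subset\sph^k$ is minimizing in every ball.
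\end{prop}

\begin{proof}
\emph{The case $k\ge5$.} Here $x'\in\R^6$, so $\lambda_{u_*}=\gamma(1)\gamma(6)/|x'|=\frac{15}8|x'|^{-1}$. The Hardy constant of $\R^6$ is $\gamma(5/2)^2\ge2$. If $u_*+\varphi$ is a competitor, then $2u_*\cdot\varphi=-|\varphi|^2$. So the difference of the energies is
\[
\int|(-\Delta)^{\frac14}\varphi|^2-\int\lambda_{u_*}|\varphi|^2 .
\]
This is non-negative by Hardy's inequality in the variable $x'$.

\smallskip\noindent\emph{The case $k\le4$.} By \cite[Section 3.2]{MP}, it suffices to show that $U_*:=\tilde u_*$ minimizes the Dirichlet integral among compactly supported perturbations $U$ with trace in $\sph^k$. By slicing we may assume $n=k+1$. By projection we may assume $|U|\le1$. The case $k=1$ is in \cite{MP}, so let $k\ge2$.

Let $z$ be the vertical variable, and let $\phi\in[0,\frac\pi2]$ be the angle from the $z$-axis. Then $U_*=f(\phi)\,x/|x|$, where $f$ increases from $0$ to $1$ and $(f'\sin^k\phi)'=kf\sin^{k-2}\phi$. Set
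\[
\sigma:=\frac{f'\sin\phi}{kf},\qquad \beta:=\frac2{kf^2}\int_0^\phi f'^2\sin\tau\cos\tau\,d\tau .
\]
The equation for $f$ gives $(k-1)\beta+k\sigma^2=1$, so $\beta,\sigma\in[0,1]$. We regard $\phi$, $\sigma$ and $\beta$ as functions of $\varrho=f(\phi)\in[0,1]$. Then $\varrho\beta'+2\beta=2\sigma\cos\phi$.

For a competitor $U$ put $F:=\beta(|U|)U$ and $\Phi:=2\int_{|U|}^1\sigma\sin\phi\,d\varrho$. Consider
\[
\mathcal N(U):=\sum_{i,j\le n}(\de_iF^i\de_jU^j-\de_jF^i\de_iU^j)+\sum_{j\le n}(\de_z\Phi\,\de_jU^j-\de_j\Phi\,\de_zU^j).
\]
This is a sum of Jacobians. Those in the first sum involve only horizontal derivatives, and $\Phi$ vanishes on $\{z=0\}$. Hence $\int\big(\mathcal N(U)-\mathcal N(U_*)\big)=0$.

At a point where $U\ne0$, rotate so that $U=|U|e_n$. Let $i,j$ range over $1,\dots,k$, and put $T:=\sum_i\de_iU^i$ and $V:=\cos\phi\,\de_nU-\sin\phi\,\de_zU$, with $\phi=\phi(|U|)$. Then
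\[
\mathcal N(U)=\beta\Big(T^2-\sum_{i,j}\de_jU^i\de_iU^j\Big)+2\sigma\Big(V^nT-\sum_iV^i\de_iU^n\Big).
\]
Since $\sum_{i,j}\big((\de_jU^i)^2+\beta\,\de_jU^i\de_iU^j\big)\ge(1+\beta)T^2/k=(\beta+\sigma^2)T^2$ and $\sigma\le1$, we get
\[
|\nabla U|^2-\mathcal N(U)\ge(V^n-\sigma T)^2\ge0 .
\]
For $U_*$ we have $\de_jU^i=\delta_{ij}f/|x|$, $\de_iU^n=V^i=0$, $V^n=\sigma T$ and $\sin\phi\,\de_nU+\cos\phi\,\de_zU=0$. So $|\nabla U_*|^2=\mathcal N(U_*)$, and $U_*$ is minimizing.
\end{proof}

\appendix
\section{Appendix}

For completeness we prove the Wallis-type bounds used above.

\begin{lem}\label{gamma}
For $\tau>\frac12$ we have $\gamma(\tau)^2\ge\tau-\frac12$. For $\tau\ge4$ we have
\[
\tau^2-\tau+0.48\le\gamma(\tau)^4\le\tau^2-\tau+0.5 .
\]
\end{lem}

\begin{proof}
The ratio $\varrho_c(\tau):=\gamma(\tau)^4/(\tau^2-\tau+c)$ tends to $1$ as $\tau\to\infty$. Since $\gamma(\tau+2)=\frac{\tau+1}\tau\gamma(\tau)$, the difference $\varrho_c(\tau)-\varrho_c(\tau+2)$ has the sign of
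\[
(2-4c)\tau^3+(3-6c)\tau^2-(4c-1)\tau-c .
\]
This is positive for $c=\frac14$ and $\tau>\frac12$, and for $c=0.48$ and $\tau\ge4$. It is negative for $c=\frac12$. Iterating $\tau\mapsto\tau+2$ gives the claims.
\end{proof}

\end{document}
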